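\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\allowdisplaybreaks[2]

\title{A power saving for sums and differences of smooth numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a power saving for the additive energy $E(x,y)$ of the
$y$-smooth integers up to $x$ in the whole range of the parameters.
There is an absolute constant $\delta>0$ such that
$E(x,y)\ll\Psi(x,y)^4/x+\Psi(x,y)^{3-\delta}$ for $2\leq y\leq x$,
where $\Psi(x,y)$ is the number of these integers. For
$y\leq(\log x)^K$ the saving holds for each individual sum and each
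nonzero difference. In particular, there are
$O_K(\Psi(x,y)^{1-\delta(K)})$ pairs of consecutive $y$-smooth
integers up to $x$. Both results follow from a bound which is uniform
over arbitrary sets of small primes. The main tool is an incidence
estimate to squarefree moduli.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020).}
Primary 11N25; Secondary 11B30, 11D45.

\noindent\textbf{Keywords.}
Smooth numbers, additive energy, consecutive smooth numbers,
$S$-unit equations, incidence bounds.

\section{Introduction}\label{sec:introduction}

A positive integer is called $y$-smooth if none of its prime factors
exceeds $y$. Let $\mathcal S(x,y)$ be the set of such integers up to
$x$, and let $\Psi(x,y)$ be its cardinality. For fixed $K>1$ one has
\begin{equation}\label{eq:psi}
 \Psi(x,(\log x)^K)=x^{1-1/K+o(1)};
\end{equation}
see the survey~\cite[(1.14)]{Granville2008}. A set which is this sparse,
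and which is defined by a multiplicative condition, should contain few
additive relations. We consider the two counting functions
\begin{align*}
 R_\pm(h;x,y)&=\#\{(m,n)\in\mathcal S(x,y)^2:m\pm n=h\}
                                      \qquad(h\ne0),\\
 E(x,y)&=\#\{(n_1,n_2,n_3,n_4)\in\mathcal S(x,y)^4:
                                      n_1+n_2=n_3+n_4\}.
\end{align*}
Thus $R_-(1;x,y)$ counts pairs of consecutive smooth numbers, and the
additive energy $E(x,y)$ is the fourth moment of the exponential sum
over $\mathcal S(x,y)$. The trivial bounds are $\Psi(x,y)$ and
$\Psi(x,y)^3$, respectively.

St\o rmer~\cite{Stormer1897} showed in 1897 that $R_-(1;x,y)$ is bounded
for fixed $y$, and Lehmer~\cite{Lehmer1964} refined his method in 1964.
The theorem of Evertse~\cite{Evertse1984} on $S$-unit equations, from
1984, gives
\[
 R_\pm(h;x,y)\leq3\cdot7^{2\pi(y)+3}.
\]
This saves a power of $\Psi(x,y)$ when $y\leq c\log x$ with a small
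constant $c$, but it is worse than trivial when $y/\log x$ is large.
For $y\leq c\log x$, a result of Bourgain, Garaev, Konyagin and
Shparlinski~\cite[Corollary~16]{BGKS2014} from 2014 implies that
$E(x,y)\asymp\Psi(x,y)^2$.

Analytic methods apply when $y$ exceeds a large power of $\log x$.
Lagarias and Soundararajan~\cite{LS2012} counted smooth solutions of
$a+b=c$ in 2012, under the Generalized Riemann Hypothesis, for
$y\geq(\log x)^{8+\varepsilon}$. Harper~\cite[Theorem~2]{Harper2016}
proved an unconditional restriction theorem in 2016. It provides an
absolute constant $K_0>1$ such that
\begin{equation}\label{eq:harper}
 E(x,y)\ll\frac{\Psi(x,y)^4}{x}\qquad((\log x)^{K_0}\leq y\leq x).
\end{equation}
In 2020, de la Bret\`eche and Drappeau~\cite{BD2020} obtained
$R_-(1;x,y)\ll_\varepsilon x\varrho(u)^{8/5-\varepsilon}$ for
$y\geq(\log x)^{C(\varepsilon)}$, where $\varrho$ is Dickman's function
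and $u=\log x/\log y$. Pascadi~\cite{Pascadi2025} improved the exponent
$8/5$ in 2025. Majeed and Shparlinski~\cite{MS2026} obtained a power
saving for $E(x,(\log x)^K)$, for every fixed $K>12$, in 2026.

The range between these two groups of results was studied by Harper,
Matthiesen and Shparlinski~\cite[Theorem~1.1]{HMS2026} in December 2026.
For fixed $c>0$ and $K>1$, they proved that
\begin{equation}\label{eq:hms}
 E(x,y)\ll\Psi(x,y)^3\exp\left(-\frac{\delta\log x}{\log\log x}\right)
 \qquad(c\log x\leq y\leq(\log x)^K),
\end{equation}
with $\delta=\delta(c,K)>0$. The saving in \eqref{eq:hms} is only
$\Psi(x,y)^{o(1)}$ as soon as $y/\log x\to\infty$. They point out that
a power saving is expected, and they conjecture the stronger bound
$E(x,y)\ll\Psi(x,y)^4/x+\Psi(x,y)^2$.

In this paper we establish the power saving throughout the missing
range. We prove it for each individual $h$, and the primes up to $y$ may
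be replaced by an arbitrary set of small primes. For a finite set $\PP$
of primes and $x\geq2$, put
\begin{align*}
 \A&=\{1\leq n\leq x:\text{every prime factor of $n$ lies in $\PP$}\},\\
 r_\pm(h)&=\#\{(m,n)\in\A^2:m\pm n=h\}.
\end{align*}
We prove the following general bound.

\begin{theorem}\label{thm:general}
For every $0<\eta<1$ there is a $\delta=\delta(\eta)>0$ with the
following property. If every prime of $\PP$ is at most $x^\delta$, and
$|\A|\leq x^{1-\eta}$, then
\begin{equation}\label{eq:general}
 r_\pm(h)\ll_\eta|\A|^{1-\delta}
\end{equation}
for all integers $h\ne0$. Consequently the additive energy of $\A$ is
$O_\eta(|\A|^{3-\delta})$.
\end{theorem}

\begin{theorem}\label{thm:smooth}
For every $K>1$ there is a $\delta(K)>0$ such that
\begin{equation}\label{eq:smooth-pointwise}
 R_\pm(h;x,y)\ll_K\Psi(x,y)^{1-\delta(K)}
 \qquad(2\leq y\leq(\log x)^K,\ h\ne0).
\end{equation}
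Moreover, there is an absolute constant $\delta>0$ such that
\begin{equation}\label{eq:smooth-energy}
 E(x,y)\ll\frac{\Psi(x,y)^4}{x}+\Psi(x,y)^{3-\delta}
 \qquad(2\leq y\leq x).
\end{equation}
\end{theorem}

Theorem~\ref{thm:general} requires no lower bound for $|\A|$, and its
constants do not depend on $\PP$. Neither hypothesis can be omitted.
Some $h$ always has $r_+(h)\geq|\A|^2/(2x)$, so \eqref{eq:general} forces
$|\A|^{1+\delta}\ll x$. If $\PP$ consists of the primes in
$(\sqrt x,2\sqrt x]$, then $\A=\PP\cup\{1\}$ is sparse, but some $h$ has
$r_+(h)\gg|\A|/\log x$. Our exponents are very small, and we do not prove
the sharp bound conjectured in~\cite{HMS2026}.

We outline the argument in its principal case, where the number of
elements of $\A$ up to $z$ behaves like $z^\sigma$. Here $\sigma$ stays
away from $1$, but it may tend to zero. Suppose that nearly $|\A|$ coprime
pairs satisfy $m\pm n=h$. A typical divisor $q$ of $n$ is then shared by
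a proportion about $q^{-\sigma}$ of the solutions. Hence the reduced
class $h\bmod q$ contains far more than its fair share of $\A$.
We combine divisors taken from several different solutions to construct
one squarefree modulus $Q$, and a large set of solutions, which occupy
only about $q^\sigma$ reduced classes modulo every divisor $q$ of $Q$.
Factoring $m$ and $n$ then gives a set $G$ of about $Q^\sigma$ classes
for which
\[
 a_1a_2\pm a_3a_4\equiv h\pmod Q
\]
has nearly $|G|^3$ solutions. This contradicts an incidence estimate,
which we deduce one prime at a time from the theorems of Stevens and
de Zeeuw~\cite{SdZ2017} and Vinh~\cite{Vinh2011}.

Several ingredients have earlier sources. Detecting a smooth value
through a smooth divisor is the starting point of~\cite{BD2020}. The
common neighbours in Section~\ref{sec:small} are found by the counting
argument of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST1954}. The treatment
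of a set of residues as a tree, with one level for each prime, comes from
the sum-product theorems of Bourgain~\cite{Bourgain2008} and of
Bourgain, Gamburd and Sarnak~\cite{BGS2010}. Lemma~\ref{lem:medium},
which handles the situation corresponding to $y\asymp\log x$, is a
version of the Chebyshev-style argument of~\cite{HMS2026}.

Section~\ref{sec:saddle} contains the counting estimates for $\A$, and
Section~\ref{sec:incidence} contains the incidence estimate. Coprime
solutions are bounded in Sections~\ref{sec:large} and~\ref{sec:small},
according to the size of an Euler product. In Section~\ref{sec:proofs}
we remove the coprimality condition and deduce both theorems.

The sign $\pm$ and the integer $h\ne0$ are arbitrary, and no constant
depends on them. We write $r^*(h)$ for the number of pairs counted by
$r_\pm(h)$ with $(m,n)=1$. For such a pair, $m$, $n$ and $h$ are pairwise
coprime. Either coordinate of a solution determines the other.
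The letter $p$ denotes a prime, $\omega(n)$ is the number of distinct
prime factors of $n$, and $\operatorname{rad}(n)$ is their product.

\section{The saddle point and elementary counting}\label{sec:saddle}

No asymptotic formula for $|\A|$ is needed. We use the upper bound of
Rankin~\cite{Rankin1938} at the saddle point, as in the work of
Hildebrand and Tenenbaum~\cite{HT1986}, and check that it loses only a
small power of $|\A|$.

Suppose that $\PP$ is nonempty. Let $\mathcal N$ be the set of all
positive integers composed of primes from $\PP$, and put
$\A(z)=\{n\in\mathcal N:n\leq z\}$. For $s>0$ write
\[
 \zeta_\PP(s)=\sum_{n\in\mathcal N}n^{-s}
             =\prod_{p\in\PP}(1-p^{-s})^{-1}.
\]
The convex function $s\log x+\log\zeta_\PP(s)$ takes its minimum at the
unique $\sigma>0$ satisfying
\begin{equation}\label{eq:saddle}
 \sum_{p\in\PP}\frac{\log p}{p^\sigma-1}=\log x.
\end{equation}
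Put
\[
 T=\sigma\log x,\qquad Z=\zeta_\PP(\sigma),\qquad H=T+\log Z,
 \qquad v_p=\sigma\log p.
\]
Then $T=\sum_{p\in\PP}v_p/(e^{v_p}-1)$, and Rankin's bound is
\begin{equation}\label{eq:rankin}
 |\A(z)|\leq z^\sigma Z\qquad(z>0).
\end{equation}
In particular $|\A|\leq e^H$.

Let $\mathbb P_s$ be the probability measure on $\mathcal N$ which gives
mass $n^{-s}/\zeta_\PP(s)$ to $n$. Under this measure the exponents of the
different primes are independent geometric variables, and
$\mathbb P_s(p\mid n)=p^{-s}$. Every element of $\A$ has
$\mathbb P_\sigma$-mass at least $e^{-H}$. Therefore
\begin{equation}\label{eq:measure}
 |\mathcal E|\leq e^H\,\mathbb P_\sigma(\mathcal E)
 \qquad(\mathcal E\subseteq\A).
\end{equation}

\begin{lemma}\label{lem:lower}
Let $0<\varepsilon<1/3$, and suppose that every prime of $\PP$ is at most
$x^{\varepsilon^3/2}$. If $H$ is sufficiently large in terms of
$\varepsilon$, then $|\A|\geq e^{(1-3\varepsilon)H}$.
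\end{lemma}

\begin{proof}
Choose $s>0$ so that $\log n$ has mean $(1-\varepsilon)\log x$ under
$\mathbb P_s$. Markov's inequality gives
$\mathbb P_s(n\leq x)\geq\varepsilon$. Put $U=s\log x$ and $w_p=s\log p$,
so that $w_p\leq\varepsilon^3U/2$. The variable $s\log n$ has mean
$\sum_pw_p/(e^{w_p}-1)=(1-\varepsilon)U$, and its variance is
\[
 \sum_{p\in\PP}\frac{w_p^2e^{w_p}}{(e^{w_p}-1)^2}
 \leq\sum_{p\in\PP}\frac{w_p}{e^{w_p}-1}(1+w_p)
 \leq U+\frac{\varepsilon^3U^2}{2}
 \leq\frac\varepsilon2(\varepsilon U+\varepsilon^{-2})^2.
\]
By Chebyshev's inequality, the integers $n\in\A$ with
$s\log n\geq(1-2\varepsilon)U-\varepsilon^{-2}$ have total mass at least
$\varepsilon/2$. Bounding the mass of each of them from above, we obtain
\[
 |\A|\geq\frac\varepsilon2\,\zeta_\PP(s)
        \exp\bigl((1-2\varepsilon)U-\varepsilon^{-2}\bigr).
\]
Since $\zeta_\PP(s)\geq1$ and $U+\log\zeta_\PP(s)\geq H$, the right side
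is $\gg_\varepsilon e^{(1-2\varepsilon)H}$.
\end{proof}

\begin{lemma}\label{lem:euler}
For $x\geq16$ one has $\log Z\ll\log x/\log\log x$, with an absolute
implied constant.
\end{lemma}

\begin{proof}
We have $\log Z=\sum_p\log(1+1/(p^\sigma-1))$. By \eqref{eq:saddle},
each $1/(p^\sigma-1)$ is at most $2\log x$. Thus the primes up to
$\sqrt{\log x}$ contribute at most $\sqrt{\log x}\log(1+2\log x)$.
The same equation bounds the contribution of the remaining primes by
$2\log x/\log\log x$.
\end{proof}

We also need the familiar fact that a smooth number has a divisor close
to any prescribed size.

\begin{lemma}\label{lem:factor}
Suppose that every prime of $\PP$ is at most $y$, and let $z\geq1$.
\begin{enumerate}
\item[(i)] If $1\leq w\leq zy$, then every $n\in\A(z)$ has a
factorization $n=dk$ with $d\leq w$ and $k\leq zy/w$.
\item[(ii)] If $n\in\mathcal N$ and $n>w\geq1$, then $n$ has a divisor in
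$(w,wy]$.
\item[(iii)] A reduced class modulo $q\leq zy$ contains at most
$|\A(zy/q)|$ elements of $\A(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $d$ be the largest divisor of $n$ not exceeding $w$. Either
$k=1$, or $dp>w$ for a prime $p\mid k$, in which case $d>w/y$.
For (ii), take the least divisor exceeding $w$. For (iii), apply (i) with
$w=q$. Since the class is reduced, $k$ determines $d$ modulo $q$, and
hence determines $d$.
\end{proof}

\section{An incidence estimate to squarefree moduli}\label{sec:incidence}

We use two results on points and lines in $\mathbb F_p^2$. Stevens and
de Zeeuw~\cite[Theorem~4]{SdZ2017} proved that a Cartesian product of two
sets of sizes $a\leq b$ has
\begin{equation}\label{eq:sdz}
 O(a^{3/4}b^{1/2}n^{3/4}+n)
\end{equation}
incidences with any $n$ lines, provided that $ab^2\leq n^3$ and
$an\leq c_0p^2$. Here $c_0>0$ is absolute.
Vinh~\cite{Vinh2011} proved that any $m$ points and $n$ lines have at most
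\begin{equation}\label{eq:vinh}
 mn/p+(pmn)^{1/2}
\end{equation}
incidences.

\begin{lemma}\label{lem:local}
Let $p\nmid h$ and $M\geq1$. If $U_1,\ldots,U_4\subseteq\mathbb F_p^\times$
have at most $M$ elements each, then the equation $a_1a_2\pm a_3a_4=h$
has $O(M^{11/4}+M^4/p)$ solutions with $a_i\in U_i$.
\end{lemma}

\begin{proof}
We may replace $M$ by $\min(\lfloor M\rfloor,p-1)$ and enlarge the sets
to have exactly $M$ elements. The solutions are the incidences between
$U_2\times U_4$ and the lines $a_1X\pm a_3Y=h$. These $M^2$ lines are
distinct because $p\nmid h$. If $M^3\leq c_0p^2$, use \eqref{eq:sdz}.
Otherwise $p^{1/2}\ll M^{3/4}$, and \eqref{eq:vinh} gives the assertion.
\end{proof}

For a composite modulus, a bound on the size of the set is not enough.
The set could fill all reduced classes modulo one divisor and be constant
modulo the complementary divisor. We exclude this by assuming a bound
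for every projection. The saving below is a fixed power of $Q^\sigma$,
however small $\sigma$ may be.

\begin{proposition}\label{prop:incidence}
There is an absolute constant $C_0\geq2$ with the following property.
Let $0<\eta\leq1/4$, $0<\sigma\leq1-\eta$ and $L\geq1$. Let $Q>1$ be
squarefree and coprime to $h$. Suppose that
$G\subseteq(\mathbb Z/Q\mathbb Z)^\times$ occupies at most $Lq^\sigma$
classes modulo $q$, for every $q\mid Q$. Then the congruence
\begin{equation}\label{eq:congruence}
 a_1a_2\pm a_3a_4\equiv h\pmod Q,\qquad a_1,a_2,a_3,a_4\in G,
\end{equation}
has at most $C_0^{\omega(Q)}L^{20}Q^{(3-\eta/21)\sigma}$ solutions.
\end{proposition}

\begin{proof}
We may suppose that $G$ is nonempty. Write $Q=p_1\cdots p_J$, and call
the residue modulo $p_j$ the $j$th coordinate. For $a\in G$, put
\[
 \mu_j(a)=
 \frac{\#\{b\in G:b\equiv a\ (\mathrm{mod}\ p_1\cdots p_j)\}}
      {\#\{b\in G:b\equiv a\ (\mathrm{mod}\ p_1\cdots p_{j-1})\}}.
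\]
This depends only on the first $j$ coordinates. When the first $j-1$ are
fixed, it is a probability distribution in the $j$th. Also
$\prod_j\mu_j(a)=1/|G|$. Define
\[
 w_j(a)=\min\bigl(1,p_j^\sigma\mu_j(a)\bigr),\qquad
 W(a)=\prod_{j=1}^Jw_j(a).
\]

We first show that $W$ is rarely small. For $I\subseteq\{1,\ldots,J\}$
write $q_I=\prod_{j\in I}p_j$. Then
\[
 \frac1{W(a)}\leq\prod_{j=1}^J\left(1+\frac1{p_j^\sigma\mu_j(a)}\right)
 =|G|\sum_Iq_I^{-\sigma}\prod_{j\notin I}\mu_j(a).
\]
Fix the coordinates indexed by $I$. Summing over the other coordinates,
from the last to the first, shows that the total of
$\prod_{j\notin I}\mu_j(a)$ is at most one. There are at most
$Lq_I^\sigma$ choices for the fixed coordinates. Hence
\begin{equation}\label{eq:weight-mean}
 \sum_{a\in G}\frac1{W(a)}\leq2^JL|G|.
\end{equation}

We next count solutions with weights. Fix the first $j-1$ coordinates of
$a_1,\ldots,a_4$, and consider those choices of their $j$th coordinates
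which solve the congruence modulo $p_j$. If
\[
 2^{-k-1}<\min_iw_j(a_i)\leq2^{-k},\qquad k\geq0,
\]
then each of the four coordinates lies in a set of at most
$2^{k+1}p_j^\sigma$ residues. Our assumptions give
$11\sigma/4\leq(3-\eta)\sigma$ and $4\sigma-1\leq(3-\eta)\sigma$.
By Lemma~\ref{lem:local}, there are $O(2^{4k}p_j^{(3-\eta)\sigma})$ such
choices. Each has $\prod_iw_j(a_i)^5\leq2^{-5k}$. Thus the sum of
$\prod_iw_j(a_i)^5$ over all the local solutions is at most
$Cp_j^{(3-\eta)\sigma}$, with $C$ absolute. Applying this for
$j=J,J-1,\ldots,1$ gives
\begin{equation}\label{eq:weighted-count}
 \sum_{\eqref{eq:congruence}}\ \prod_{i=1}^4W(a_i)^5
 \leq C^JQ^{(3-\eta)\sigma}.
\end{equation}

Put $V=Q^{\eta\sigma/21}$, and call $a\in G$ exceptional if
$1/W(a)>2^JLV$. By \eqref{eq:weight-mean}, at most $|G|/V$ elements are
exceptional. Any three variables in \eqref{eq:congruence} determine the
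fourth, since they are units. The solutions with an exceptional variable
therefore number at most $4|G|^3/V\leq4L^3Q^{3\sigma}/V$.
By \eqref{eq:weighted-count}, the other solutions number at most
\[
 (2^JLV)^{20}C^JQ^{(3-\eta)\sigma}=(2^{20}C)^JL^{20}Q^{3\sigma}/V.
\]
Adding the two bounds proves the proposition.
\end{proof}

\section{Coprime solutions when the Euler product is large}
\label{sec:large}

This section treats the case $\log Z\gg T$, which for smooth numbers
corresponds to $y\ll\log x$. A positive proportion of $H$ then comes
from primes with bounded $v_p$, and no incidence estimate is required.
For $b\geq1$, put
\begin{gather*}
 \PP_1=\{p\in\PP:v_p<1/16\},\qquad
 \Sigma=\sum_{p\in\PP_1}\log(1/v_p),\\
 \PP_2=\{p\in\PP:1/16\leq v_p\leq b\},\qquad M=|\PP_2|.
\end{gather*}

A prime of $\PP_1$ divides most elements of $\A$, so coprimality is
already a strong restriction.

\begin{lemma}\label{lem:tiny}
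One has $r^*(h)\leq2e^{H-\Sigma/4}$.
\end{lemma}

\begin{proof}
If $(m,n)=1$, each prime of $\PP_1$ fails to divide $m$ or fails to
divide $n$. Hence one of these integers has no prime factor in some set
$\mathcal U\subseteq\PP_1$ with
$\sum_{p\in\mathcal U}\log(1/v_p)\geq\Sigma/2$. By \eqref{eq:measure},
the number of elements of $\A$ with no prime factor in $\mathcal U$ is at
most
\[
 e^H\prod_{p\in\mathcal U}(1-e^{-v_p})
 \leq e^H\prod_{p\in\mathcal U}v_p\leq e^{H-\Sigma/2}.
\]
There are at most $2^{|\PP_1|}\leq e^{\Sigma/4}$ choices of $\mathcal U$.
\end{proof}

For $\PP_2$ we count a solution once for each of many divisors of $n$,
as in~\cite{HMS2026}. The required bound in a progression comes from
multiplying by small elements of $\mathcal N$; compare
Granville~\cite{Granville1993}.

\begin{lemma}\label{lem:medium}
There is a $t=t(b)>0$ such that $r^*(h)\ll_be^{H-tM}$.
\end{lemma}

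\begin{proof}
Put $\theta=e^{-b}$, and choose $0<t\leq\theta/8$ so small that
\begin{equation}\label{eq:t-choice}
 (te^b)^{1/(16b)}\leq\frac{\theta}{2e^2}.
\end{equation}
Set $j=\lfloor tM\rfloor$ and $i=\lfloor j/(16b)\rfloor$. We may assume
that $i\geq1$, since otherwise $M\ll_b1$ and the assertion is trivial.

Under $\mathbb P_\sigma$, the events $p\mid n$ for $p\in\PP_2$ are
independent and have probability at least $\theta$. By Chernoff's
inequality and \eqref{eq:measure}, at most
$e^{H-\theta M/8}\leq e^{H-tM}$ elements of $\A$ have fewer than
$\theta M/2$ distinct prime factors in $\PP_2$. We discard the solutions
in which $n$ is such an element. Every remaining $n$ has at least
$(\theta M/(2j))^j$ divisors $q$ which are products of $j$ distinct primes
of $\PP_2$. The total number of these products is at most $(eM/j)^j$.

Fix one such $q$ which divides $n$ in some coprime solution. Then
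$(q,h)=1$, and every solution with $q\mid n$ has $m\equiv h\pmod q$.
Let $d$ run over the products of $i$ distinct primes of $\PP_2$. There
are $\binom Mi\geq t^{-i}$ of them, and
\[
 d^\sigma\leq e^{ib}\leq e^{j/16}\leq q^\sigma.
\]
If $m\equiv h\pmod q$, the product $dm$ determines $d$ modulo $q$, and
hence determines both $d$ and $m$. By \eqref{eq:rankin}, these products
take at most $e^{H+ib}$ values. Consequently at most $e^H(te^b)^i$
elements $m\in\A$ satisfy $m\equiv h\pmod q$.

It follows that the number of remaining solutions is at most
\[
 (2e/\theta)^j(te^b)^ie^H\ll_be^{H-j}\ll e^{H-tM},
\]
where we used \eqref{eq:t-choice}.
\end{proof}

\begin{proposition}\label{prop:large}
For every $0<\rho<1$ there is a $c=c(\rho)>0$ such that
$r^*(h)\ll_\rho e^{(1-c)H}$ whenever $\log Z\geq\rho T$.
\end{proposition}

\begin{proof}
Take $b=2/\rho$. The quantity $-\log(1-e^{-v})$ is at most $2\log(1/v)$
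for $v<1/16$, at most $4$ for $v\geq1/16$, and at most
$b^{-1}v/(e^v-1)$ for $v>b$. Therefore
\[
 \log Z\leq2\Sigma+4M+\frac{\rho T}2\leq2\Sigma+4M+\frac12\log Z.
\]
Since $H\leq(2/\rho)\log Z$, we obtain $\max(\Sigma,M)\geq\rho H/32$.
Now apply Lemma~\ref{lem:tiny} or Lemma~\ref{lem:medium}.
\end{proof}

\section{Coprime solutions when the Euler product is small}
\label{sec:small}

When $\log Z$ is small in comparison with $T$, Rankin's bound behaves
like a pure power. An element of $\A$ can then be split into factors,
and the factors counted separately, with a negligible loss. We use this
twice, first to construct a modulus and then to construct solutions of
\eqref{eq:congruence}.

\subsection{Choice of parameters}

Let $0<\eta\leq1/4$. Fix an integer $\ell\geq\max(10^5/\eta,\log C_0)$,
and put
\begin{equation}\label{eq:parameters}
 \varepsilon=\frac1{3\ell},\qquad\xi=\varepsilon^2,\qquad
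 \rho=\frac{\xi^2}{2}\exp(-2/\xi^2).
\end{equation}
Thus $\ell\varepsilon=1/3$ and $\ell\xi=\varepsilon/3$. Throughout this
section we assume that
\begin{equation}\label{eq:standing}
 \sigma\leq1-\eta,\qquad\max\PP\leq x^\xi,\qquad\log Z\leq\rho T.
\end{equation}
We apply Lemma~\ref{lem:factor} with $y=x^\xi$. Write $N=x^\sigma=e^T$.
By \eqref{eq:rankin},
\begin{equation}\label{eq:power}
 \sum_{f\in\mathcal N}f^{-\sigma}=Z\leq N^\xi,\qquad
 |\A(z)|\leq z^\sigma N^\xi\quad(z>0).
\end{equation}

\begin{lemma}\label{lem:radical}
Every $R\in\A$ has $\omega(R)\leq\xi^2T$, and at most $N^{3\xi}$ elements
of $\A$ are composed of primes dividing $R$.
\end{lemma}

\begin{proof}
Since $\sum_{p\mid R}v_p\leq T$, at most $\xi^2T/2$ primes dividing $R$
have $v_p>2/\xi^2$. Since $\sum_{p\in\PP}e^{-v_p}\leq\log Z\leq\rho T$, at
most $\xi^2T/2$ primes of $\PP$ have $v_p\leq2/\xi^2$. This proves the
first assertion.

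For the second, use Rankin's method with exponent $\xi\sigma$. Concavity
gives $1-e^{-\xi v}\geq\xi(1-e^{-v})$, so the count is at most
\[
 N^\xi\prod_{p\mid R}(1-e^{-\xi v_p})^{-1}
 \leq N^\xi\xi^{-\omega(R)}Z\leq N^{3\xi}.\qedhere
\]
\end{proof}

\subsection{A modulus at which the solutions are concentrated}

A large divisor of $n$ is shared by too few solutions for our purposes.
We instead take small divisors from $\ell$ solutions whose values of $m$
have a large common factor. Their product is a fixed power of $x$, while
the proportion of common factors retained is $N^{-O(\varepsilon)}$.

\begin{proposition}\label{prop:modulus}
Suppose that $r^*(h)\geq N^{1-\xi}$ and that $N$ is sufficiently large in
terms of $\ell$. Then there are a squarefree $Q\in\mathcal N$ and a set
$\mathcal B$ of coprime solutions $(m,n)\in\A^2$ with the following
properties.
\begin{enumerate}
\item[(i)] $x^{1/7}\leq Q\leq x^{1/2}$ and
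$|\mathcal B|\geq N^{1-5\varepsilon}$.
\item[(ii)] $(mnh,Q)=1$ for every $(m,n)\in\mathcal B$.
\item[(iii)] For every $q\mid Q$, the integers $m$ occurring in
$\mathcal B$ occupy at most $q^\sigma N^{4\varepsilon}$ classes modulo
$q$. The same holds for the integers $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathcal D=\A(x^\varepsilon)$, $\mathcal K=\A(x^{1-\varepsilon+\xi})$
and $\mathcal Q=\A(x^{\varepsilon+\xi})$. By \eqref{eq:power},
\[
 |\mathcal D|\leq N^{\varepsilon+\xi},\qquad
 |\mathcal K|\leq N^{1-\varepsilon+2\xi},\qquad
 |\mathcal Q|\leq N^{\varepsilon+2\xi}.
\]
For each coprime solution, use Lemma~\ref{lem:factor}(i) to fix a
factorization $m=dk$ with $d\in\mathcal D$ and $k\in\mathcal K$.

For $f\in\mathcal N$, call a class modulo $f$ \emph{heavy} if it contains
at least $f^{-\sigma}N^{1-\varepsilon-4\xi}$ elements of $\mathcal K$.
There are at most $f^\sigma N^{6\xi}$ heavy classes. Discard a solution
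if, for some $f\mid n$, the class of $k$ modulo $f$ is not heavy.
When $f\mid n$, we have $(d,f)=1$ and $dk\equiv h\pmod f$. Thus $f$ and
$d$ determine the class of $k$, and the number of discarded solutions is
at most
\[
 |\mathcal D|\sum_{f\in\mathcal N}f^{-\sigma}N^{1-\varepsilon-4\xi}
 \leq N^{1-2\xi}.
\]
Discard also the at most $N^{\varepsilon+\xi}$ solutions with
$n\leq x^\varepsilon$. At least $N^{1-2\xi}$ solutions remain.

For each remaining solution, use Lemma~\ref{lem:factor}(ii) to fix a
divisor $q\in\mathcal Q$ of $n$ with $q>x^\varepsilon$. The pair $(k,q)$
determines the solution, because $(k,q)=1$, $dk\equiv h\pmod q$ and
$d<q$. These pairs are therefore the edges of a bipartite graph between
$\mathcal K$ and $\mathcal Q$ with at least $N^{1-2\xi}$ edges. If
$(k,q)$ is an edge, then $(q,h)=1$, and $k$ lies in a heavy class modulo
every divisor of $q$. H\"older's inequality gives
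\[
 \sum_{k\in\mathcal K}(\deg k)^\ell
 \geq N^{1-2\xi}\left(\frac{N^{1-2\xi}}{|\mathcal K|}\right)^{\ell-1}
 \geq N^{1-2\xi+(\ell-1)(\varepsilon-4\xi)}
 \geq N^{4/3-3\varepsilon}.
\]

The left side is the sum, over $(q_1,\ldots,q_\ell)\in\mathcal Q^\ell$, of
the number of common neighbours of $q_1,\ldots,q_\ell$. There are at most
$N^{1/3+\varepsilon}$ tuples. By Lemma~\ref{lem:radical}, those with
$\operatorname{rad}(q_1\cdots q_\ell)<x^{1/6}$ number at most
\[
 |\A(x^{1/6})|N^{3\ell\xi}\leq N^{1/6+2\varepsilon}.
\]
Since $|\mathcal K|\leq N$, they contribute at most
$N^{7/6+2\varepsilon}$ to the sum. Hence some tuple has at least
$\frac12N^{1-4\varepsilon}$ common neighbours and satisfies
\[
 x^{1/6}\leq Q_0:=\operatorname{rad}(q_1\cdots q_\ell)
 \leq x^{\ell(\varepsilon+\xi)}\leq x^{1/2}.
\]
For this tuple $(Q_0,h)=1$.

Every $q\mid Q_0$ is a product of pairwise coprime integers
$f_1,\ldots,f_\ell$ with $f_i\mid q_i$. A common neighbour lies in a heavy
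class modulo each $f_i$. By the Chinese remainder theorem, the common
neighbours occupy at most
$q^\sigma N^{6\ell\xi}=q^\sigma N^{2\varepsilon}$ classes modulo $q$.
For each common neighbour $k$, select one solution whose fixed
factorization $m=dk$ involves this $k$. The selected values of $m$ occupy
at most $|\mathcal D|q^\sigma N^{2\varepsilon}\leq q^\sigma N^{4\varepsilon}$
classes modulo $q$. Since $m\pm n=h$, the same is true of $n$.

It remains to arrange coprimality. Among the selected solutions, the pair
$g_1=(m,Q_0)$, $g_2=(n,Q_0)$ takes at most
$3^{\omega(Q_0)}\leq N^{2\xi^2}$ values. Let $\mathcal B$ be a largest
subset on which this pair is constant. Then
\[
 N^{1-5\varepsilon}\leq|\mathcal B|\leq|\A(x/g_i)|
 \leq g_i^{-\sigma}N^{1+\xi}\qquad(i=1,2),
\]
so $g_1,g_2\leq x^{6\varepsilon}$. Take $Q=Q_0/(g_1g_2)$. Since $Q_0$ is
squarefree and $1/6-12\varepsilon\geq1/7$, all three properties hold.
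\end{proof}

\subsection{From concentrated solutions to incidences}

We now transfer the concentration from $m$ and $n$ to their factors.

\begin{proposition}\label{prop:many}
Let $Q$ and $\mathcal B$ be as in Proposition~\ref{prop:modulus}, with $N$
sufficiently large. There is a set
$G\subseteq(\mathbb Z/Q\mathbb Z)^\times$ which occupies at most
$q^\sigma N^{11\varepsilon}$ classes modulo each $q\mid Q$, and for which
\eqref{eq:congruence} has at least $Q^{3\sigma}N^{-15\varepsilon}$
solutions.
\end{proposition}

\begin{proof}
Put $\mathcal F=\A(x^{1/2+\xi})$, so that $|\mathcal F|\leq N^{1/2+2\xi}$.
For each $(m,n)\in\mathcal B$, fix factorizations $m=m_1m_2$ and
$n=n_1n_2$ with all four factors in $\mathcal F$. For $q\mid Q$, call a
class modulo $q$ \emph{popular} if it contains at least
$q^{-\sigma}N^{1/2-10\varepsilon}$ elements of $\mathcal F$. There are at
most $q^\sigma N^{11\varepsilon}$ popular classes. Let $G$ consist of the
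reduced classes modulo $Q$ whose reductions modulo all $q\mid Q$ are
popular. This set has the required projections.

Fix $q\mid Q$. Since $(m_2,q)=1$, the integer $m_2$ and the class of $m$
modulo $q$ determine the class of $m_1$. By property~(iii), the number of
members of $\mathcal B$ for which this last class is not popular is at
most
\[
 |\mathcal F|\cdot q^\sigma N^{4\varepsilon}\cdot
 q^{-\sigma}N^{1/2-10\varepsilon}\leq N^{1-6\varepsilon+2\xi}.
\]
The same bound holds for each of the other three factors. There are
$2^{\omega(Q)}\leq N^{\xi^2}$ divisors $q$. Thus all four factors reduce
into $G$ on a subset $\mathcal B'\subseteq\mathcal B$ with
$|\mathcal B'|\geq\frac12N^{1-5\varepsilon}$.

By Lemma~\ref{lem:factor}(iii) and \eqref{eq:power}, a reduced class
modulo $Q$ contains at most $Q^{-\sigma}N^{1/2+3\xi}$ elements of
$\mathcal F$. Prescribing $m_1$ and $m_2$ modulo $Q$ therefore leaves at
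most
\[
 D=Q^{-2\sigma}N^{1+6\xi}
\]
members of $\mathcal B'$. So does prescribing $n_1$ and $n_2$.

For a class $z\bmod Q$, let $B_z$ count the members of $\mathcal B'$ with
$m\equiv z\pmod Q$. There are then at least $B_z/D$ pairs
$(a_1,a_2)\in G^2$ with $a_1a_2\equiv z$, and at least $B_z/D$ pairs
$(a_3,a_4)\in G^2$ with $\pm a_3a_4\equiv h-z$. Any two such pairs together
solve \eqref{eq:congruence}. At most $Q^\sigma N^{4\varepsilon}$ of the
$B_z$ are nonzero, so Cauchy's inequality shows that the number of
solutions is at least
\[
 \sum_z\frac{B_z^2}{D^2}
 \geq\frac{|\mathcal B'|^2}{Q^\sigma N^{4\varepsilon}D^2}
 \geq\frac14Q^{3\sigma}N^{-14\varepsilon-12\xi}
 \geq Q^{3\sigma}N^{-15\varepsilon}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:small}
Under \eqref{eq:standing}, one has $r^*(h)\ll_\ell e^{(1-\xi)H}$.
\end{corollary}

\begin{proof}
Since $T\leq H\leq2T$, we may assume that $N$ is large, and it suffices to
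prove $r^*(h)<N^{1-\xi}$. Otherwise Propositions~\ref{prop:modulus}
and~\ref{prop:many} apply. Proposition~\ref{prop:incidence}, with
$L=N^{11\varepsilon}$, then gives
\[
 Q^{3\sigma}N^{-15\varepsilon}
 \leq C_0^{\omega(Q)}N^{220\varepsilon}Q^{(3-\eta/21)\sigma}.
\]
By Lemma~\ref{lem:radical},
$C_0^{\omega(Q)}\leq N^{\ell\xi^2}\leq N^\varepsilon$. Also
$Q^\sigma\geq N^{1/7}$. It follows that $\eta/147\leq236\varepsilon$,
which contradicts $\varepsilon\leq\eta/(3\cdot10^5)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first combine the two preceding sections, and express the result in
terms of $|\A|$.

\begin{proposition}\label{prop:coprime}
For every $0<\eta\leq1/2$ there is a $\delta_0=\delta_0(\eta)\in(0,1)$
such that $r^*(h)\ll_\eta|\A|^{1-\delta_0}$ whenever every prime of $\PP$
is at most $x^{\delta_0}$ and $|\A|\leq x^{1-\eta}$.
\end{proposition}

\begin{proof}
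Choose the parameters \eqref{eq:parameters} with $\eta/2$ in place of
$\eta$. Proposition~\ref{prop:large} and Corollary~\ref{cor:small} give a
constant $0<c\leq\xi$, depending only on $\eta$, such that
\[
 r^*(h)\ll_\eta e^{(1-c)H}
 \quad\text{if $\sigma\leq1-\eta/2$ and $\max\PP\leq x^c$}.
\]
Put $\lambda=\min(c,\eta)/10$ and $\delta_0=\lambda^3/2$. We may assume
that $|\A|$ is large in terms of $\eta$. Then $\PP$ is nonempty and $H$ is
large. Lemma~\ref{lem:lower} gives $H\leq(1-3\lambda)^{-1}\log|\A|$.
Consequently
\[
 \sigma\leq\frac H{\log x}\leq\frac{1-\eta}{1-3\lambda}\leq1-\frac\eta2,
 \qquad(1-c)H\leq\left(1-\frac c2\right)\log|\A|.
\]
Since $\delta_0\leq c/2$, the assertion follows.
\end{proof}

The number of divisors of $h$ can be comparable to $|\A|$, so common
factors cannot be removed by the divisor bound. We use the uniformity of
Proposition~\ref{prop:coprime} in the set of primes instead.

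\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may suppose that $\eta\leq1/2$. Put
\[
 \delta_0=\delta_0(\eta/4),\qquad\gamma=\frac{\delta_0}{100},\qquad
 \lambda=\frac{\min(\gamma,\eta)}{10},\qquad\delta=\frac{\lambda^3}2.
\]
Then $\delta\leq\min(\gamma\delta_0,\gamma/2)$. We may also suppose that
$|h|\leq2x$ and that $|\A|$ is large in terms of $\eta$, so that $x$ and
$H$ are large. As in the preceding proof, Lemma~\ref{lem:lower} gives
\begin{equation}\label{eq:final-setup}
 \sigma\leq1-\eta/2,\qquad e^{(1-\gamma)H}\leq|\A|^{1-\gamma/2}.
\end{equation}

For $g\in\A$ dividing $h$, let
\[
 x_g=x^{1+\gamma}/g,\qquad
 \A_g=\{k\in\A(x_g):(k,h/g)=1\}.
\]
Thus $\A_g$ consists of the integers up to $x_g$ composed of those primes
of $\PP$ which do not divide $h/g$. A solution with $(m,n)=g$ gives a
coprime solution $(m/g,n/g)\in\A_g^2$ of the equation with right side
$h/g$. If $k\in\A_g$, then $(gk,h)=g$. The sets $g\A_g$ are therefore
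disjoint, and \eqref{eq:rankin} gives
\begin{equation}\label{eq:disjoint}
 \sum_g|\A_g|\leq|\A(x^{1+\gamma})|\leq e^{(1+\gamma)H}.
\end{equation}

Since $x_g\geq x^\gamma$, every prime of $\PP$ is at most
$x_g^{\delta_0}$. Lemma~\ref{lem:euler} and \eqref{eq:final-setup} show
that $|\A_g|\leq x_g^\sigma Z\leq x_g^{1-\eta/4}$. Hence
Proposition~\ref{prop:coprime} applies to each $\A_g$. By
\eqref{eq:disjoint}, the values of $g$ with $|\A_g|\geq e^{H/50}$
contribute
\[
 \ll_\eta e^{-\delta_0H/50}\sum_g|\A_g|\leq e^{(1-\gamma)H}
\]
solutions.

Let $\mathcal E$ be the union of the sets $\A_g$ with $|\A_g|<e^{H/50}$.
The pair $(m/g,n/g)$ determines $g$, because $h\ne0$. The remaining
solutions therefore number at most $|\mathcal E|^2$. Write $\PP_h$ for
the set of primes of $\PP$ dividing $h$. We have
$2^{|\PP_h|}\leq|\A(2x)|\leq2e^H$, and so $|\PP_h|\leq2H$.

Take $k\in\A_g$ with $|\A_g|<e^{H/50}$, and let $\mathcal U$ be the set
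of primes of $\PP_h$ dividing $k$. None of the primes of
$\mathcal U\cup(\PP\setminus\PP_h)$ divides $h/g$. Thus $\A_g$ contains
every integer up to $k$ composed of these primes. It follows that $k$ is
one of the first $e^{H/50}$ such integers. It also follows that
$2^{|\mathcal U|}<e^{H/50}$, whence $|\mathcal U|\leq H/30$. The number
of subsets of $\PP_h$ satisfying this last inequality is at most
\[
 20^{H/30}\left(1+\frac1{20}\right)^{|\PP_h|}\leq e^{H/5}.
\]
Consequently $|\mathcal E|\leq e^{H/5+H/50}\leq e^{H/4}$. Together with
\eqref{eq:final-setup}, these estimates give
\[
 r_\pm(h)\ll_\eta e^{(1-\gamma)H}+e^{H/2}\ll|\A|^{1-\delta}.
\]
Finally, the additive energy of $\A$ is
$\sum_hr_+(h)^2\leq|\A|^2\max_hr_+(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Take $\eta=1/(2K)$, and let $\PP$ be the set of primes up to $y$.
If $y\leq(\log x)^K$ and $x$ is sufficiently large in terms of $K$, then
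$y\leq x^{\delta(\eta)}$, and \eqref{eq:psi} gives
$\Psi(x,y)\leq x^{1-\eta}$. Theorem~\ref{thm:general} now gives
\eqref{eq:smooth-pointwise}, together with
\[
 E(x,y)\ll_K\Psi(x,y)^{3-\delta(K)}\qquad(2\leq y\leq(\log x)^K).
\]
Bounded values of $x$ are covered by the implied constants. Taking
$K=K_0$, and using Harper's bound \eqref{eq:harper} for larger $y$, we
obtain \eqref{eq:smooth-energy}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bourgain2008}
J.~Bourgain.
\newblock The sum-product theorem in $\mathbb Z_q$ with $q$ arbitrary.
\newblock {\em J. Anal. Math.}, 106:1--93, 2008.

\bibitem{BGS2010}
J.~Bourgain, A.~Gamburd, and P.~Sarnak.
\newblock Affine linear sieve, expanders, and sum-product.
\newblock {\em Invent. Math.}, 179:559--644, 2010.

\bibitem{BGKS2014}
J.~Bourgain, M.~Z. Garaev, S.~V. Konyagin, and I.~E. Shparlinski.
\newblock Multiplicative congruences with variables from short intervals.
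\newblock {\em J. Anal. Math.}, 124:117--147, 2014.

\bibitem{BD2020}
R.~de~la Bret\`eche and S.~Drappeau.
\newblock Niveau de r\'epartition des polyn\^omes quadratiques et crible
  majorant pour les entiers friables.
\newblock {\em J. Eur. Math. Soc.}, 22(5):1577--1624, 2020.

\bibitem{Evertse1984}
J.-H. Evertse.
\newblock On equations in $S$-units and the Thue--Mahler equation.
\newblock {\em Invent. Math.}, 75:561--584, 1984.

\bibitem{Granville1993}
A.~Granville.
\newblock Integers, without large prime factors, in arithmetic
  progressions. I.
\newblock {\em Acta Math.}, 170:255--273, 1993.

\bibitem{Granville2008}
A.~Granville.
\newblock Smooth numbers: computational number theory and beyond.
\newblock In {\em Algorithmic number theory: lattices, number fields,
  curves and cryptography}, pages 267--323. Cambridge Univ. Press, 2008.

\bibitem{Harper2016}
A.~J. Harper.
\newblock Minor arcs, mean values, and restriction theory for exponential
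  sums over smooth numbers.
\newblock {\em Compos. Math.}, 152:1121--1158, 2016.

\bibitem{HMS2026}
A.~J. Harper, L.~Matthiesen, and I.~E. Shparlinski.
\newblock Bounding the additive energy of smooth numbers.
\newblock arXiv:2612.05935, December 2026.

\bibitem{HT1986}
A.~Hildebrand and G.~Tenenbaum.
\newblock On integers free of large prime factors.
\newblock {\em Trans. Amer. Math. Soc.}, 296:265--290, 1986.

\bibitem{KST1954}
T.~K\H{o}v\'ari, V.~T. S\'os, and P.~Tur\'an.
\newblock On a problem of K.~Zarankiewicz.
\newblock {\em Colloq. Math.}, 3:50--57, 1954.

\bibitem{LS2012}
J.~C. Lagarias and K.~Soundararajan.
\newblock Counting smooth solutions to the equation $A+B=C$.
\newblock {\em Proc. Lond. Math. Soc. (3)}, 104:770--798, 2012.

\bibitem{Lehmer1964}
D.~H. Lehmer.
\newblock On a problem of St\"ormer.
\newblock {\em Illinois J. Math.}, 8:57--79, 1964.

\bibitem{MS2026}
F.~Majeed and I.~E. Shparlinski.
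\newblock Mean value theorems with smooth numbers.
\newblock {\em J. Math. Anal. Appl.}, 556:Art. 130218, 2026.

\bibitem{Pascadi2025}
A.~Pascadi.
\newblock On the exponents of distribution of primes and smooth numbers.
\newblock arXiv:2505.00653, 2025.

\bibitem{Rankin1938}
R.~A. Rankin.
\newblock The difference between consecutive prime numbers.
\newblock {\em J. London Math. Soc.}, 13:242--247, 1938.

\bibitem{SdZ2017}
S.~Stevens and F.~de~Zeeuw.
\newblock An improved point-line incidence bound over arbitrary fields.
\newblock {\em Bull. Lond. Math. Soc.}, 49:842--858, 2017.

\bibitem{Stormer1897}
C.~St\o rmer.
\newblock Quelques th\'eor\`emes sur l'\'equation de Pell $x^2-Dy^2=\pm1$
  et leurs applications.
\newblock {\em Skrifter Videnskabs-selskabet (Christiania), Mat.-Naturv.
  Kl.}, I(2), 1897.

\bibitem{Vinh2011}
L.~A. Vinh.
\newblock The Szemer\'edi--Trotter type theorem and the sum-product
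  estimate in finite fields.
\newblock {\em European J. Combin.}, 32:1177--1181, 2011.

\end{thebibliography}
\end{document}
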